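# The large-N limit of the log-Sobolev constant of mean-field particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit, as $N\to\infty$, of the optimal log-Sobolev constant of $N$ weakly interacting diffusions. The pair potentials are smooth and may be non-convex, with forces of super-linear growth. Delgadino, Gvalani, Pavliotis and Smith conjectured that the limit is the Polyak–Łojasiewicz constant of the McKean–Vlasov free energy. We prove this for exchangeable laws. For general laws the equality can fail, and we prove that the limit is a multi-species version of that constant. We also show that the log-Sobolev inequality holds uniformly in $N$ if and only if the McKean–Vlasov equation has exactly one stationary state and that state is non-degenerate.

## 1. Introduction

### 1.1 Setting

Let $\mathcal X$ be $\mathbb R^d$ or a flat torus. Let $V$ and $W$ be smooth, with $W(x,y)=W(y,x)$, and consider

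$$dX^i_t=-\nabla V(X^i_t)\,dt-\frac1N\sum_{j=1}^N\nabla_1W(X^i_t,X^j_t)\,dt+\sqrt2\,dB^i_t. \tag{1.1}$$

Put $U(x,y)=V(x)+V(y)+W(x,y)$. On $\mathbb R^d$ write $\langle x\rangle=(1+|x|^2)^{1/2}$ and assume, for some $p\ge2$,

$$|\nabla^2U(z)|\le C\langle z\rangle^{p-2},\qquad z\cdot\nabla U(z)\ge c|z|^p-C\qquad(z\in\mathbb R^{2d}). \tag{A}$$

On the torus nothing is assumed, and we set $p=2$, $\langle x\rangle=1$.

No convexity or smallness is required. For example, let $p>2$ and $W=w(x-y)$. Then (A) holds if $V$ and $w$ satisfy the Hessian bound, $x\cdot\nabla V\ge c|x|^p-C$, and $-\nabla w$ is one-sided Lipschitz.

Such super-linear convolution drifts are studied by Chen, dos Reis and Stockinger [CRS]. They prove ergodicity under strong dissipativity, which excludes their double-well example $V=x^4/16-x^2/2$, $w=x^4/4$, and they leave uniform-in-time propagation of chaos open. We find the exact condition for exponential ergodicity in entropy, uniformly in $N$, together with the exact limiting rate. We treat gradient drifts and additive noise; the multiplicative noise of [CRS] is not covered.

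Write $\rho f=\int f\,d\rho$. For a kernel $R$, write $R\zeta(x)=\int R(x,y)\zeta(dy)$ and $R[\zeta]=\iint R\,d\zeta\,d\zeta$. All one-particle laws have finite $p$-th moment. Relative entropy and Fisher information are

$$H(\nu|M)=\int\log\frac{d\nu}{dM}\,d\nu,\qquad I(\nu|M)=4\int\Big|\nabla\sqrt{\tfrac{d\nu}{dM}}\Big|^2dM.$$

Their versions relative to Lebesgue measure are denoted $S(\nu)$ and $I(\nu)$.

Let $\mu_N=\frac1N\sum_i\delta_{x_i}$ and $U_N=\frac N2U[\mu_N]$. The invariant law of (1.1) is $M_N\propto e^{-U_N}$. Its log-Sobolev constant, which is the optimal rate of entropy decay, and the exchangeable version of that constant are

$$\lambda_N=\inf_\nu\frac{I(\nu|M_N)}{H(\nu|M_N)},\qquad \lambda_N^{\rm sym}=\inf_{\nu\text{ exchangeable}}\frac{I(\nu|M_N)}{H(\nu|M_N)}.$$

All such infima are over arguments with finite numerator and positive denominator.

Let $u_\rho=U\rho$, and let $\mathcal G\rho$ be the probability measure proportional to $e^{-u_\rho}$. A *stationary state* is a solution of $\rho=\mathcal G\rho$. The free energy, its dissipation and its Polyak–Łojasiewicz (PL) constant are

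$$F(\rho)=S(\rho)+\tfrac12U[\rho],\qquad D(\rho)=I(\rho|\mathcal G\rho),\qquad \lambda_\infty=\inf_\rho\frac{D(\rho)}{F(\rho)-F_*},$$

where $F_*=\inf F$.

### 1.2 Previous results

Delgadino, Gvalani, Pavliotis and Smith [DGPS] proved $\limsup\lambda_N\le\lambda_\infty$ and conjectured that $\lambda_N\to\lambda_\infty$. The known lower bounds are as follows.

- Uniform log-Sobolev inequalities hold for convex potentials [Ma], weak interactions [GLWZ] and flat-convex energies [W1, CNZ].
- Bauerschmidt, Bodineau and Dagallier [BBD] reach the critical temperature for a class of double-well models with quadratic interaction. For more general interactions they assume strong convexity of a coarse-grained free energy.
- Wang [W2] proves a *defective* inequality for exchangeable laws, with constant arbitrarily close to $\lambda_\infty$, for interactions of bounded-plus-quadratic type.
- Monmarché [Mo] proves that $\lambda_\infty>0$ implies $\liminf\lambda_N>0$ for a class of energies whose non-convex part depends on finitely many observables, assuming a unique minimiser. He does not identify the limit. In his framework of general energies he also gives a counterexample with several minimisers.

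According to [Mo], the equality $\lim\lambda_N=\lambda_\infty$ was known only in toy models.

### 1.3 New results

For a finite family $(\rho_1,\dots,\rho_k)$ of laws, write $\operatorname{av}=\frac1k\sum_{a=1}^k$ and $\bar\rho=\operatorname{av}\rho_a$. Define

$$\hat F=\operatorname{av}S(\rho_a)+\tfrac12U[\bar\rho]-F_*,\qquad \hat D=\operatorname{av}I(\rho_a|\mathcal G\bar\rho),\qquad \hat\lambda=\inf_{k,\ \rho_1,\dots,\rho_k}\frac{\hat D}{\hat F}.$$

This is the PL constant of a population split into labelled species that all move in the same mean field. Taking $k=1$ gives $\hat\lambda\le\lambda_\infty$.

**Theorem 1.** Under (A),
$$\lim_{N\to\infty}\lambda_N^{\rm sym}=\lambda_\infty\qquad\text{and}\qquad\lim_{N\to\infty}\lambda_N=\hat\lambda.$$

Call a stationary state $m$ *non-degenerate* if there is no nonzero $f\in L^2(m)$ with $mf=0$ for which $f+W(fm)$ is constant.

**Theorem 2.** Under (A), the following are equivalent:

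- (a) $\inf_N\lambda_N>0$;
- (b) $\lambda_\infty>0$;
- (c) $\hat\lambda>0$;
- (d) there is exactly one stationary state, and it is non-degenerate.

In particular, for smooth pair potentials, uniqueness of the minimiser follows from (b). The two limits in Theorem 1 can differ, so the conjecture as stated in [DGPS] is false even when the minimiser is unique.

**Proposition 3.** On $\mathbb R/2\pi\mathbb Z$ with $V=0$ and $W=\cos(x-y)$, we have $\lim\lambda_N=2<\lambda_\infty$.

**Corollary 4.** Assume (d), with stationary state $m$. Let $\nu_t$ be the law of (1.1) started from $\rho_0^{\otimes N}$, where $F(\rho_0)<\infty$. Then
$$N^{-1}\mathcal W_2^2(\nu_t,m^{\otimes N})\le C(e^{-ct}+N^{-1}).$$
Suppose also that $\nabla^2U$ is bounded below, and that $\rho_t$ is the law of a solution of the McKean–Vlasov SDE with $\rho_t\langle x\rangle^{2p-2}\le Ce^{Ct}$. Then, for some $\vartheta>0$,
$$\sup_{t\ge0}N^{-1}\mathcal W_2^2(\nu_t,\rho_t^{\otimes N})\le CN^{-\vartheta}.$$

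Section 3 analyses the free energy, and Section 4 gives the upper bounds. The lower bounds take three steps. Section 5 proves a defective inequality with the sharp constant. Section 6 treats bounded functions, by transporting the product of $m^{\otimes N}$ and a Gaussian measure approximately onto $M_N$. Section 7 combines these two facts to remove the defect with no loss in the constant.

## 2. Preliminaries

Put $q=2p-2\ge p$ and $\|\zeta\|=\int\langle x\rangle^p\,d|\zeta|$. We use convexity of $H$ and $I$, and the following standard facts [BGL].

- The log-Sobolev inequality tensorises.
- A defective log-Sobolev inequality and a Poincaré inequality together give a log-Sobolev inequality.
- In dimension $n$,
$$S(\rho)\le\varepsilon I(\rho)+C_\varepsilon n. \tag{2.1}$$
- If $\pi\propto e^{-u}$ is smooth and $|\nabla u|^2-2\Delta u$ is bounded below, then
$$I(\rho|\pi)=I(\rho)+\int(|\nabla u|^2-2\Delta u)\,d\rho. \tag{2.2}$$

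**Lemma 5.** With $s=\mu\langle x\rangle^p$, we have
$$|\nabla u_\mu|^2-2\Delta u_\mu\ge c\langle x\rangle^q-Cs^{q/p}, \tag{2.3}$$
$$\int|\nabla u_\mu|^2d\mu\ge c\,\mu\langle x\rangle^q-C,\qquad \int|\Delta u_\mu|\,d\mu\le\varepsilon\,\mu\langle x\rangle^q+C_\varepsilon. \tag{2.4}$$
Consequently every family satisfies
$$\hat D\ge\operatorname{av}I(\rho_a)+c\,\bar\rho\langle x\rangle^q-C. \tag{2.5}$$

*Proof.* Only $\mathbb R^d$ needs an argument. By (A), $x\cdot\nabla_1U(x,0)\ge c|x|^p-C$ and
$$|\nabla_1U(x,y)-\nabla_1U(x,0)|\le C|y|(\langle x\rangle+\langle y\rangle)^{p-2}.$$
Young's inequality gives
$$x\cdot\nabla u_\mu(x)\ge c|x|^p-Cs, \tag{2.6}$$
so $\langle x\rangle^q\le C|\nabla u_\mu(x)|^2+Cs^{q/p}$.

By symmetry, $\int x\cdot\nabla u_\mu\,d\mu=\frac12\int z\cdot\nabla U\,d\mu^{\otimes2}\ge cs-C$. Cauchy–Schwarz and $\mu|x|^2\le s^{2/p}$ then give $s^{q/p}\le C\int|\nabla u_\mu|^2d\mu+C$.

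Finally, $|\Delta u_\mu|\le C(\langle x\rangle^{p-2}+\mu\langle y\rangle^{p-2})$. These bounds prove (2.3) and (2.4), and (2.5) follows from (2.2). ∎

In the same way,
$$|\nabla U_N|^2=N\int|\nabla u_{\mu_N}|^2d\mu_N,\qquad|\Delta U_N|\le N(\varepsilon\,\mu_N\langle x\rangle^q+C_\varepsilon). \tag{2.7}$$

**Lemma 6.** Let $\mu\langle x\rangle^p\le s$, $\pi=\mathcal G\mu$, $\rho=h^2\pi$ with $h\ge0$, and $I=I(\rho|\pi)$. Then
$$H(\rho|\pi)+\int\langle x\rangle^q(h-1)^2d\pi\le C_sI,\qquad\|\rho-\pi\|\le C_s(\sqrt I+I),\qquad\rho\langle x\rangle^q\le C_s(1+I).$$
The embedding $H^1(\pi)\subset L^2(\pi)$ is compact. On $\{\mu\langle x\rangle^p\le s\}$, the map $\mathcal G$ is continuous from the weak topology to $\|\cdot\|$.

*Proof.* By (2.6) and (A),
$$c\langle x\rangle^p-C_s\le-\log\pi\le C_s\langle x\rangle^p. \tag{2.8}$$
By (2.2) and (2.3), there is a ball $B$ depending on $s$ such that
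$$\int\langle x\rangle^qf^2d\pi\le C_s\int|\nabla f|^2d\pi+C_s\int_Bf^2d\pi. \tag{2.9}$$
The Poincaré inequality and Rellich's theorem on $B$ now give a Poincaré inequality for $\pi$ and the compact embedding.

By (2.1)–(2.3) and (2.8), $H(\rho|\pi)\le C_s(1+I)$. Tightening gives $H(\rho|\pi)\le C_sI$.

Next, $\pi(h-1)^2\le2\operatorname{Var}_\pi h\le C_sI$. Applying (2.9) to $h-1$ gives the weighted bound. The other two estimates follow from $h^2-1=2(h-1)+(h-1)^2$.

For continuity, $U(x,y)-U(0,y)$ is $O(\langle y\rangle^{p-1})$ for fixed $x$. Thus $u_\mu(x)-u_\mu(0)$ is weakly continuous in $\mu$, and (2.8) allows dominated convergence. ∎

Using (2.7), the same proof gives $\lambda_N>0$ for each fixed $N$.

**Centring.** For a stationary state $m$, set
$$K(x,y)=U(x,y)-u_m(x)-u_m(y)+U[m].$$
This kernel is *centred*, meaning $Km=0$. It is an average of double differences of $U$, so
$$|K(x,y)|\le C\langle x\rangle^{p-1}\langle y\rangle^{p-1},\qquad|\nabla_1K(x,y)|\le C\langle x\rangle^{p-2}\langle y\rangle^{p-1}. \tag{2.10}$$
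Moreover,
$$\mathcal G\rho\propto e^{-K\rho}m,\qquad F(\rho)-F(m)=H(\rho|m)+\tfrac12K[\rho].$$
We also write $K$ for the self-adjoint Hilbert–Schmidt operator $f\mapsto K(fm)$ on $L^2(m)$. Non-degeneracy means that $1+K$ is injective, hence invertible.

For a family, put $\bar H=\operatorname{av}H(\rho_a|m)$ and $\bar I=\operatorname{av}I(\rho_a|m)$. If $m$ minimises $F$, then
$$\hat F=\bar H+\tfrac12K[\bar\rho],\qquad\hat D=\operatorname{av}\int\Big|\nabla\log\frac{\rho_a}m+\nabla K\bar\rho\Big|^2d\rho_a. \tag{2.11}$$

## 3. The free energy

Since $U\ge c\langle z\rangle^p-C$, the sublevel sets of $F$ are weakly compact and have bounded $p$-th moments. So the set $\mathcal M$ of minimisers is nonempty and compact.

Direct expansion gives
$$F(\rho')-F(\rho)=H(\rho'|\mathcal G\rho)-H(\rho|\mathcal G\rho)+\tfrac12U[\rho'-\rho]. \tag{3.1}$$
Let $T_\tau\rho=(1-\tau)\rho+\tau\mathcal G\rho$. On $\{F\le A\}$, convexity of $H$ gives
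$$F(T_\tau\rho)\le F(\rho)-\tau H(\rho|\mathcal G\rho)+C_A\tau^2. \tag{3.2}$$
Hence minimisers are stationary. By Lemma 6, the weak and norm topologies agree on $\mathcal M$.

**Proposition 7.** (b) implies (d).

The proof adapts a finite-dimensional idea: the minimisers of a smooth PL function form a contractible manifold [RB, BCR].

*Proof.* Under (b), every stationary state is a minimiser.

*Step 1: $\mathcal M$ is a manifold without boundary.* Fix $m\in\mathcal M$. Let $\mathcal B$ be the Banach space of continuous $\psi$ with $m\psi=0$ and $\sup|\psi|/\langle x\rangle^{p-1}<\infty$. Put
$$\rho_\psi\propto e^\psi m,\qquad\Xi(\psi)=\psi+K\rho_\psi.$$
By (2.8) and (2.10), $\Xi:\mathcal B\to\mathcal B$ is smooth, with $\Xi'(0)=1+K$. Its zeros correspond homeomorphically to stationary states, through $\psi=-K\rho$.

Let $\Pi$ be the $L^2(m)$-projection onto the finite-dimensional space $\mathcal N=\ker(1+K)$. Since $K$ maps $L^2(m)$ boundedly into $\mathcal B$, we have $\mathcal N\subset\mathcal B$, and $1+K$ is invertible on $\mathcal B\cap\mathcal N^\perp$.

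By the implicit function theorem, the small solutions of $(1-\Pi)\Xi(\psi)=0$ form a smooth graph $\psi(e)=e+O(|e|^2)$ over $e\in\mathcal N$. Put
$$\xi(e)=\Xi(\psi(e))\in\mathcal N,\qquad f(e)=F(\rho_{\psi(e)})-F_*\ge0.$$
Then $\xi(e)=O(|e|^2)$, and
$$f'(e)e'=\operatorname{Cov}_{\rho_{\psi(e)}}\big(\xi(e),\psi'(e)e'\big).$$
Thus $\nabla^2f(0)=0$, and $|\xi|\le2|\nabla f|$ near $0$.

By (2.10), $D(\rho_{\psi(e)})=\int|\nabla_x\xi(e)|^2d\rho_{\psi(e)}\le C|\xi(e)|^2$. So (b) gives $f\le C_0|\nabla f|^2$ near $0$.

Fix $t>2C_0$. For $e$ close enough to $0$, Taylor's formula and $\nabla^2f(0)=0$ give
$$0\le f(e-t\nabla f(e))\le f(e)-\tfrac t2|\nabla f(e)|^2\le(C_0-\tfrac t2)|\nabla f(e)|^2.$$
Hence $\nabla f=0$ and $\xi=0$ near $0$. A neighbourhood of $m$ in $\mathcal M$ is therefore homeomorphic to an open subset of $\mathcal N$.

*Step 2: $\mathcal M$ is contractible.* Choose $A>F_*+1$ such that $\{F\le A\}$ contains $(1-t)\rho+tm$ for all $\rho\in\mathcal M$ and $t\in[0,1]$. A compact manifold is an absolute neighbourhood retract. So there is a retraction $r$ onto $\mathcal M$ from a neighbourhood of $\mathcal M$ in $\{F\le A\}$. By compactness, this neighbourhood contains $\{F\le F_*+2\varepsilon\}$ for some $\varepsilon\in(0,1/2)$.

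We claim that $H(\rho|\mathcal G\rho)$ is bounded away from zero on $\{F_*+\varepsilon\le F\le A\}$. Suppose it tends to zero along a sequence $\rho_n$ in this set, with $\rho_n\to\rho$ weakly. Then $\rho$ is stationary, hence a minimiser, and (3.1) gives
$$F(\rho_n)\le F_*+H(\rho_n|\mathcal G\rho_n)-\tfrac12U[\rho-\rho_n].$$
Here $U[\rho-\rho_n]=K[\rho-\rho_n]\to0$ by (2.10). This is a contradiction.

By (3.2), for small $\tau$ and large $n$, the continuous map $T_\tau^n$ sends $\{F\le A\}$ into $\{F\le F_*+2\varepsilon\}$. It fixes $\mathcal M$ pointwise. Thus $(t,\rho)\mapsto r\big(T_\tau^n((1-t)\rho+tm)\big)$ contracts $\mathcal M$.

A compact connected manifold without boundary has nonzero top homology mod 2. If it is contractible, it is a point. Hence $\mathcal M=\{m\}$ and $\mathcal N=\{0\}$. ∎

**Proposition 8.** (d) implies (c). Moreover, under (d),
$$\hat D\le A\quad\Longrightarrow\quad\bar I\le C_A\hat D. \tag{3.3}$$

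*Proof.* The stationary state $m$ is the minimiser. We first show that
$$D(\rho)\le A\quad\Longrightarrow\quad\|\rho-m\|^2\le C_AD(\rho). \tag{3.4}$$
Otherwise there are $\rho_n=m+\zeta_n$ with $D(\rho_n)\le A$ and $\|\zeta_n\|^2>nD(\rho_n)$. By (2.5) their moments are bounded, so $D(\rho_n)\to0$. Lemma 6 gives $\|\rho_n-\mathcal G\rho_n\|=o(\|\zeta_n\|)$.

Every weak limit point is then stationary, so $\|\zeta_n\|\to0$ by continuity of $\mathcal G$. Expanding $\mathcal G$ at $m$ shows that $\zeta_n'=\zeta_n+(K\zeta_n)m$ has norm $o(\|\zeta_n\|)$. But $(1+K)(K\zeta_n)=K\zeta_n'$, so $\|K\zeta_n\|_{L^2(m)}\le C\|\zeta_n'\|$. Hence $\|\zeta_n\|\le C\|\zeta_n'\|$, a contradiction.

By convexity, $D(\bar\rho)\le\hat D$. So (2.5), (2.10), (2.11) and (3.4) give
$$\bar I\le2\hat D+2\int|\nabla K\bar\rho|^2d\bar\rho\le2\hat D+C_A\|\bar\rho-m\|^2\le C_A\hat D,$$
which is (3.3).

If $\hat D\le1$, then $\hat F\le C\bar I+C\|\bar\rho-m\|^2\le C\hat D$. If $\hat D\ge1$, then $\hat F\le C\hat D$ by (2.1) and (2.5). ∎

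Since $\hat\lambda\le\lambda_\infty$, conditions (b), (c) and (d) are equivalent.

## 4. Upper bounds and consequences of the PL inequality

Fix a family with $\hat D<\infty$. Let $\nu$ be the product law whose $N$ factors run cyclically through the family. The $q$-th moments are finite by (2.5), so the law of large numbers in $L^2$ gives $N^{-1}I(\nu|M_N)\to\hat D$.

Testing the Gibbs variational principle with $m^{\otimes N}$, for $m\in\mathcal M$, gives $\log\int e^{-U_N}\ge-NF_*-C$. Hence $\liminf N^{-1}H(\nu|M_N)\ge\hat F$. For $k=1$ the law $\nu$ is exchangeable. Therefore, as in [DGPS],
$$\limsup\lambda_N\le\hat\lambda,\qquad\limsup\lambda_N^{\rm sym}\le\lambda_\infty. \tag{4.1}$$

This proves Theorem 1 when $\lambda_\infty=0$. **From here through Section 7, assume (b)–(d)**, and let $m$ be the stationary state.

**Lemma 9.**

1. $\hat\lambda H(\rho|m)\le I(\rho|m)$ for all $\rho$.
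2. $1+K\ge c>0$ on $L^2(m)$. For centred $\varphi\in H^1(m)$,
$$\langle\varphi,(1+K)^{-1}\varphi\rangle\le\frac2{\lambda_\infty}\int|\nabla\varphi|^2dm.$$
3. For $0\le\lambda<\lambda_\infty$, there is $C$ such that, for all $\rho$ and $\mu$,
$$\lambda H(\rho|m)\le I(\rho|m)+C,\qquad\tfrac\lambda2U[\mu]\le\int|\nabla u_\mu|^2d\mu+C.$$

*Proof.* (1) For the family $(\rho,m,\dots,m)$ with $k\to\infty$ members, (2.11) gives $k\hat F\to H(\rho|m)$ and $k\hat D\to I(\rho|m)$.

(2) Apply the PL inequality to $(1+tf)m$, with $f\in C_c^\infty+\mathbb R$ centred, and let $t\to0$. This gives
$$0\le\tfrac{\lambda_\infty}2\langle f,(1+K)f\rangle\le\int|\nabla(1+K)f|^2dm.$$
Since $K:L^2(m)\to H^1(m)$ is bounded, this extends to $f=(1+K)^{-1}\varphi$. A nonnegative invertible operator is bounded below by a positive constant.

(3) If $p>2$, or on the torus, then $\langle x\rangle^p\le\varepsilon\langle x\rangle^q+C_\varepsilon$. Both bounds then follow from (2.1)–(2.4) and (2.8). Now let $p=2$ on $\mathbb R^d$.

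For the first bound, put $I=I(\rho|m)$ and $\rho'=(1-t)m+t\rho$. We have $H(\rho'|m)\ge tH(\rho|m)-\log2$ and $I(\rho'|m)\le tI$. The PL inequality for $\rho'$, with (2.10) and Lemma 6, gives
$$\lambda_\infty\big(tH(\rho|m)-\log2-Ct^2(1+I)\big)\le\big(\sqrt{tI}+Ct\sqrt{1+I}\big)^2.$$
Divide by $t$ and take $t$ small.

For the second bound, put $\rho=\mu*N(0,\mathrm{Id})$ and $a^2=\int|\nabla u_\mu|^2d\mu$. Since $I(\rho)\le d$ and $\nabla^2U$ is bounded,
$$\sqrt{D(\rho)}\le a+C,\qquad F(\rho)\ge\tfrac12U[\mu]-\varepsilon\mu\langle x\rangle^2-C_\varepsilon.$$
Apply the PL inequality and use $\mu\langle x\rangle^2\le C(1+a^2)$ from (2.4). ∎

We prove both lower bounds together.

- In the *general case*, all laws and functions on $\mathcal X^N$ are admissible, as are all families, and $\lambda_*=\hat\lambda$.
- In the *symmetric case*, only permutation-invariant laws and functions, and one-member families, are admissible, and $\lambda_*=\lambda_\infty$.

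Put $P=m^{\otimes N}$ and $L=\Delta-\nabla u_m\cdot\nabla$. For a kernel $R$ put $\Phi_R=\frac N2R[\mu_N]$, and let $\Phi=\Phi_K$. Then $M_N=Z_N^{-1}e^{-\Phi}P$.

## 5. A defective inequality with the sharp constant

**Proposition 10.** For $0\le\lambda<\lambda_*$, there is $C$ such that, for all large $N$ and all admissible $\nu$,
$$\lambda H(\nu|M_N)\le I(\nu|M_N)+C. \tag{5.1}$$
Moreover,
$$\sup_N\big(I(M_N|P)+H(M_N|P)+|\log Z_N|\big)<\infty. \tag{5.2}$$

In this section $\mathbb E$ is expectation under $\nu$. We write $I=I(\nu|M_N)$, $I_0=I(\nu|P)$ and $H_0=H(\nu|P)$. We may assume $I<\infty$; then $I_0<\infty$ by (2.2), (2.4) and (2.7).

Let $\rho^i=h_i^2m$ be the conditional law of $X_i$ given all the other coordinates, and put $I_i=I(\rho^i|m)$. Then $\sum_i\mathbb EI_i=I_0$.

### 5.1 Reduction to finite rank

**Lemma 11.** Suppose $\nu$ is supported in $\{\mu_N\langle x\rangle^p\le2\Lambda\}$. Let $R$ be a smooth, symmetric, centred kernel with
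$$|R(x,y)|\le\varepsilon\langle x\rangle^p\langle y\rangle^p,\qquad|\nabla_1R(x,y)|\le\varepsilon\langle x\rangle^{p-1}\langle y\rangle^p. \tag{5.3}$$
Then $|\mathbb E\Phi_R|\le C_\Lambda\varepsilon(1+I_0)$ and $\mathbb E|\nabla\Phi_R|^2\le C_\Lambda\varepsilon^2(1+I_0)$.

*Proof.* By scaling, take $\varepsilon=1$. Use $\langle X_i\rangle^p\le2\Lambda N$, the bound $h_i^2\le2+2(h_i-1)^2$, and Lemma 6. They give
$$\mathbb E\langle X_i\rangle^{2p}\le C(1+N\mathbb EI_i),\qquad\mathbb E\langle X_i\rangle^{4p-2}\le C(1+N^2\mathbb EI_i). \tag{5.4}$$

Let $\mu^i=\frac1N\sum_{j\ne i}\delta_{X_j}$ and $b=(1+I_0)/N$. Let $\varphi$ be centred with $|\varphi|\le\langle x\rangle^p$, and put $a=\mathbb E(\mu_N\varphi)^2$. By (5.4), $\frac1N\sum_i\mathbb E(\mu^i\varphi)^2\le2a+Cb$. Also $|\mu^i\varphi|\le2\Lambda$ and $|\rho^i\varphi|\le C(\sqrt{I_i}+I_i)$. Hence
$$a=\frac1{N^2}\sum_i\mathbb E\varphi(X_i)^2+\frac1N\sum_i\mathbb E[(\rho^i\varphi)(\mu^i\varphi)]\le Cb+C\sqrt{b(a+b)}.$$
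So $a\le Cb$. Apply this to $R(x,\cdot)$ and $\nabla_1R(x,\cdot)$, divided by their weights in $x$, and integrate against $m(dx)$. We obtain
$$\sum_i\mathbb E\|R\mu^i\|_{H^1(m)}^2\le C(1+I_0). \tag{5.5}$$

The function $R\mu^i$ is centred, with $|R\mu^i|\le C\langle x\rangle^p$ and $|\nabla R\mu^i|^2\le C\langle x\rangle^q$. Lemma 6 therefore gives
$$\Big|\int R\mu^i\,d\rho^i\Big|\le C\|R\mu^i\|_{L^2(m)}\sqrt{I_i}+CI_i,\qquad\int|\nabla R\mu^i|^2d\rho^i\le2\|\nabla R\mu^i\|^2_{L^2(m)}+CI_i.$$
Finally,
$$2\Phi_R=\sum_i\Big(R\mu^i(X_i)+\tfrac1NR(X_i,X_i)\Big),\qquad\nabla_i\Phi_R=\nabla R\mu^i(X_i)+\tfrac1N\nabla_1R(X_i,X_i).$$
Sum over $i$, using (5.5) for the first terms and (5.4) for the diagonal terms. ∎

For each $\varepsilon\in(0,1)$ we can write $K=K_\varepsilon+R$, where $R$ satisfies (5.3) and $K_\varepsilon$ is a symmetric finite sum of products of centred functions $\varphi_a\in C_c^\infty+\mathbb R$. To do so, cut off $K$ outside a large ball, which by (2.10) makes a small error in the sense of (5.3). Then approximate $K$ in $C^1$ on the support of the cutoff by a symmetric polynomial (trigonometric on the torus), and centre the result.

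Let $\theta$ be the vector of bounded centred functions listing the $\varphi_a$, the $L\varphi_a$, and the $\nabla\varphi_a\cdot\nabla\varphi_b-m(\nabla\varphi_a\cdot\nabla\varphi_b)$. Define
$$G(\mu)=\int\big(|\nabla K_\varepsilon\mu|^2-2LK_\varepsilon\mu\big)d\mu-\tfrac\lambda2K_\varepsilon[\mu].$$
This is a polynomial in $\mu\theta$ with no constant or linear term. Integration by parts gives
$$I^\varepsilon-\lambda\mathbb E\Phi_{K_\varepsilon}=I_0+N\,\mathbb EG(\mu_N)+O_\varepsilon(1),\qquad I^\varepsilon:=\mathbb E\Big|\nabla\log\frac{d\nu}{dP}+\nabla\Phi_{K_\varepsilon}\Big|^2. \tag{5.6}$$
The error term is $-\frac2N\sum_i\mathbb E(\nabla_1\cdot\nabla_2K_\varepsilon)(X_i,X_i)$.

### 5.2 A stable form of the PL inequality

**Lemma 12.** Fix $\Lambda$ and $0\le\lambda<\lambda_*$. There is $c\in(0,1)$, independent of $\varepsilon$, with the following property. For all small $\varepsilon$, every admissible family with $\bar I<\infty$, and every $\mu$ with $\mu\langle x\rangle^p\le2\Lambda$,
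$$\bar I-\lambda\bar H+G(\mu)\ge c\bar I-C_\varepsilon|\mu\theta-\bar\rho\theta|^2. \tag{5.7}$$

*Proof.* Put $\beta=|\mu\theta-\bar\rho\theta|$. By Lemma 9(3), $\lambda\bar H\le(1-c_0)\bar I+C$ for some $c_0>0$. Since $G$ is bounded, (5.7) holds when $\beta\ge\beta_\varepsilon$, for any fixed $\beta_\varepsilon>0$.

We may therefore assume that $\beta$ is so small that $|\nabla K_\varepsilon(\bar\rho-\mu)|\le1$ and $|K_\varepsilon[\bar\rho]-K_\varepsilon[\mu]|\le1$. Then, with $C$ independent of $\varepsilon$,
$$|\nabla K_\varepsilon\bar\rho|\le C\langle x\rangle^{p-2}+C\varepsilon\langle x\rangle^{p-1},\qquad|K_\varepsilon[\bar\rho]|\le C. \tag{5.8}$$

Define $\hat F_\varepsilon$ and $\hat D_\varepsilon$ by (2.11) with $K_\varepsilon$ in place of $K$. Integration by parts gives
$$\bar I-\lambda\bar H+G(\bar\rho)=\hat D_\varepsilon-\lambda\hat F_\varepsilon.$$
We show that this is at least $c\bar I$.

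*Large $\bar I$.* By (5.8) and $\bar\rho\langle x\rangle^q\le C(1+\bar I)$, for every $\eta>0$,
$$\int|\nabla K_\varepsilon\bar\rho|^2d\bar\rho\le C(\eta+\varepsilon^2)\bar I+C_\eta.$$
So there is $A$, independent of small $\varepsilon$, such that $\bar I\ge A$ implies $\hat D_\varepsilon\ge(1-c_0/2)\bar I$ and $\hat D_\varepsilon-\lambda\hat F_\varepsilon\ge c_0\bar I/4$.

*The case $\bar I\le A$.* Lemma 6 gives $\|\bar\rho-m\|^2\le C_A\bar I$ and $\bar\rho\langle x\rangle^q\le C_A$. By (2.10) and (5.3),
$$\hat D\le C_A\bar I,\qquad|\hat D_\varepsilon-\hat D|+|\hat F_\varepsilon-\hat F|\le C_A\varepsilon\bar I.$$
The definition of $\lambda_*$ and (3.3) give $\hat D-\lambda\hat F\ge(1-\lambda/\lambda_*)\hat D\ge c_A\bar I$. The required bound follows for small $\varepsilon$.

It remains to replace $G(\bar\rho)$ by $G(\mu)$. Since $G$ has no linear term, $|G(\mu)-G(\bar\rho)|\le C_\varepsilon(|\bar\rho\theta|+\beta)\beta$. Pinsker's inequality and Lemma 6 give $|\bar\rho\theta|^2\le C_\varepsilon\bar I$. Young's inequality now yields (5.7), with $c$ halved. ∎

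### 5.3 Proof of Proposition 10

We prove that, for large $N$ and admissible $\nu$,
$$I\ge\lambda(H_0+\mathbb E\Phi)+cI_0-C. \tag{5.9}$$

*Step 1: large moments.* We have $H_0+\mathbb E\Phi=S(\nu)+\mathbb EU_N-NF_*$. Use (2.1), (2.2), (2.4), (2.7), and Lemma 9(3) with a constant slightly larger than $\lambda$. They give
$$I-\lambda(H_0+\mathbb E\Phi)\ge c\big(I(\nu)+N\mathbb E\mu_N\langle x\rangle^q\big)-CN.$$
Also $I_0\le C(I(\nu)+N\mathbb E\mu_N\langle x\rangle^q)$. We can thus fix $\Lambda>1$ so that (5.9) holds whenever $\nu$ is supported in $\{\mu_N\langle x\rangle^p\ge\Lambda\}$.

*Step 2: bounded moments.* Let $\nu$ be supported in $\{\mu_N\langle x\rangle^p\le2\Lambda\}$. Following the conditional approximation idea of [W2], let $\nu_j$ be the conditional law of $X_j$ given $X_1,\dots,X_{j-1}$. The chain rule and convexity give
$$H_0=\sum_j\mathbb EH(\nu_j|m),\qquad\mathbb EI(\nu_j|m)\le\mathbb EI_j.$$

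In the general case, apply Lemma 12 to the family $(\nu_1,\dots,\nu_N)$ and $\mu=\mu_N$. The terms $\theta(X_j)-\nu_j\theta$ are bounded martingale differences, so $\mathbb E|\mu_N\theta-\bar\nu\theta|^2\le C_\varepsilon/N$. Multiplying (5.7) by $N$ and taking expectations gives
$$I_0-\lambda H_0+N\mathbb EG(\mu_N)\ge cI_0-C_\varepsilon. \tag{5.10}$$

In the symmetric case, apply Lemma 12 to the single law $\nu_k$, where $k=\lceil(1-\eta)N\rceil$. By exchangeability, $\mathbb EI(\nu_j|m)\le I_0/N$ for every $j$. For $j\le k$, the law $\nu_j$ is a conditional expectation of $\nu_k$. Using convexity for $j\le k$ and Lemma 6 for $j>k$, we get
$$H_0\le N\mathbb EH(\nu_k|m)+C\eta I_0.$$
Let $\mu'$ be the empirical measure of the first $k-1$ particles, and $\mu''$ that of the rest. Exchangeability gives
$$\mathbb E|\mu'\theta-\mu''\theta|^2=\tfrac12\Big(\frac1{k-1}+\frac1{N-k+1}\Big)\mathbb E|\theta(X_1)-\theta(X_2)|^2$$
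and $\nu_k\theta=\mathbb E[\mu''\theta\mid X_1,\dots,X_{k-1}]$. Thus $\nu_k\theta$ and $\mu_N\theta$ are both within $C_{\varepsilon,\eta}N^{-1/2}$ of $\mu'\theta$ in $L^2$. Choosing $\eta$ small, independently of $\varepsilon$, gives (5.10) again.

Lemma 11, applied to $R$ and to $K_\varepsilon$, gives
$$I\ge I^\varepsilon-C\varepsilon(1+I_0),\qquad|\mathbb E\Phi_R|\le C\varepsilon(1+I_0).$$
Together with (5.6) and (5.10), this proves (5.9) once $\varepsilon$ is small.

*Step 3: gluing.* Choose smooth functions $\chi_1,\chi_2$ of $\mu_N\langle x\rangle^p$, supported in the two regions above, with $\chi_1^2+\chi_2^2=1$. Write $\chi_j^2\nu=p_j\nu^{(j)}$ with $\nu^{(j)}$ a probability measure. Then
$$\sum_jp_jI(\nu^{(j)}|M_N)=I+4\sum_j\mathbb E|\nabla\chi_j|^2\le I+\frac CN\mathbb E\mu_N\langle x\rangle^q\le I+\frac CN(1+I_0).$$
The right side of (5.9) is convex in $\nu$. So (5.9) holds for every admissible $\nu$ when $N$ is large.

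*Step 4: the partition function.* Taking $\lambda=0$ and $\nu=M_N$ in (5.9) bounds $I(M_N|P)$. The log-Sobolev inequality for $P$ then bounds $H(M_N|P)$. By the entropy inequality, every event $E$ satisfies
$$M_N(E)\le\frac C{\log(1/P(E))}. \tag{5.11}$$
Since $K$ is centred, $\Phi$ is bounded in $L^2(P)$. Hence $M_N(|\Phi|\le A)\ge1/2$ for some fixed $A$, which gives $Z_N\le2e^A$. Jensen's inequality gives $Z_N\ge c$. This proves (5.2).

Finally, $H(\nu|M_N)=H_0+\mathbb E\Phi+\log Z_N$, so (5.9) gives (5.1). ∎

## 6. The sharp inequality for bounded functions

Fix $0<\lambda<\lambda_*$. Write $\operatorname{Ent}_M(f)=M(f\log f)-Mf\log Mf$, and define
$$\delta_N(g)=4\int|\nabla g|^2dM_N-\lambda\operatorname{Ent}_{M_N}(g^2).$$

**Proposition 13.** Let $N\to\infty$ along any sequence. Let $g_N$ be admissible, with $\|g_N\|_\infty$ and $\int|\nabla g_N|^2dM_N$ bounded. Then $\liminf\delta_N(g_N)\ge0$.

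*Proof.* By approximation, take $g_N$ smooth. Below, $\omega(\varepsilon)$ denotes quantities that tend to zero with $\varepsilon$ and depend only on $\lambda$ and the bounds on $g_N$.

*Step 1: cutoffs.* Suppose $0\le\chi\le1$, $M_N(\chi\ne1)\le\varepsilon$ and $\int g_N^2|\nabla\chi|^2dM_N\le\varepsilon$. Then
$$\delta_N(\chi g_N)\le\delta_N(g_N)+\omega(\varepsilon). \tag{6.1}$$
This follows from the product rule and the uniform continuity of $t\log t$ on bounded intervals.

By (5.2), $\int|\nabla\Phi|^2dM_N=I(M_N|P)$ is bounded. By (5.11), $\Phi$ is tight under $M_N$. Using a cutoff in $\Phi/A$ with $A$ large, it suffices to treat functions $g_N$ supported in $\{|\Phi|\le A\}$ for a fixed $A$. On that set $dM_N/dP$ is bounded above and below. In particular, $g_N$ is bounded in $H^1(P)$. Passing to a subsequence, assume that $\delta_N(g_N)$ converges.

Fix $\varepsilon>0$. We will choose, in this order, a small $\eta>0$, an integer $n$, and functions $\varphi_1,\dots,\varphi_n$. Then we let $N\to\infty$.

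*Step 2: the Gaussian measure.* By Lemma 6, the centred subspace of $L^2(m)$ has an orthonormal basis with $-Le_a=\gamma_ae_a$ and $0<\gamma_a\uparrow\infty$. Define
$$B=(\langle e_a,Ke_b\rangle)_{a,b\le n},\qquad\Gamma=\operatorname{diag}(\gamma_1,\dots,\gamma_n),\qquad\Sigma=(1+B)^{-1}.$$
The inverse of a compression of a positive operator is at most the compression of its inverse. So Lemma 9(2) gives
$$\Sigma\le\frac2{\lambda_\infty}\Gamma. \tag{6.2}$$
Let $\mathfrak g=N(0,\Sigma)$. Its density relative to the standard Gaussian is
$$\kappa(y)=\det(1+B)^{1/2}e^{-y\cdot By/2}.$$
Its relative entropy is $\frac12\sum_b\big(\log(1+b)-\frac b{1+b}\big)$, summed over the eigenvalues of $B$. Since $1+B\ge c$ and $K$ is Hilbert–Schmidt, this is bounded independently of $n$. Hence
$$\mathfrak g(\kappa\ge t)\le C/\log t\qquad(t>1), \tag{6.3}$$
with $C$ independent of $n$.

Chernoff's theorem [Ch] states that every power of a Schrödinger operator with smooth potential bounded below is essentially self-adjoint on $C_c^\infty$. Conjugation by $\sqrt m$ turns $-L$ into such an operator, by (2.3). So $C_c^\infty$ is a core for $L^2$, the square of $L$.

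We can therefore choose $\psi_a\in C_c^\infty$ such that $\varphi_a=-L\psi_a$ is arbitrarily close to $e_a$ in $H^1(m)$. By Gram–Schmidt, take the $\varphi_a$ orthonormal in $L^2(m)$. Then $v_a=\nabla\psi_a$ is close to $\nabla e_a/\gamma_a$ in $L^2(m)$, and $m(v_a\cdot\nabla\varphi_b)=\delta_{ab}$.

Choose $n$ and the $\varphi_a$ so that $R=K-\sum_{a,b}B_{ab}\varphi_a\otimes\varphi_b$ has norm at most $\eta$ in $H^1(m\otimes m)$. Put
$$Y_a(x)=N^{-1/2}\sum_i\varphi_a(x_i),\qquad r=\Phi_R-P\Phi_R.$$
Then
$$\Phi=\tfrac12Y\cdot BY+\text{const}+r,\qquad\limsup_N\|r\|_{H^1(P)}\le C\eta. \tag{6.4}$$
Indeed, the off-diagonal terms of $\Phi_R$ are orthogonal in $H^1(P)$ because $R$ is centred. The centred diagonal part has norm $O(N^{-1/2})$.

*Step 3: the transport map.* Let $Q=P\otimes\mathfrak g$. For $(x,y)\in\mathcal X^N\times\mathbb R^n$, define
$$z=y-Y(x),\qquad x_i'=x_i+N^{-1/2}\sum_az_av_a(x_i).$$
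This map moves each particle slightly, so as to change $Y$ to approximately $y$.

For small $t\in\mathbb R^n$, the map $x\mapsto x+\sum_at_av_a(x)$ is a diffeomorphism of $\mathcal X$. The image of $m$ has $m$-density
$$1+t\cdot\varphi+t\cdot\Theta t+O(|t|^3)$$
uniformly, where $\Theta$ is a symmetric $C_c^\infty$ matrix. Conservation of mass gives $m\Theta=0$.

Put $\ell=\log N$. Let $\Omega_0$ be the set of configurations on which $|Y|\le\ell$ and the empirical averages of
$$\Theta_{ab},\quad\varphi_a\varphi_b,\quad v_a\cdot v_b,\quad v_a\cdot\nabla\varphi_b,\quad\nabla\varphi_a\cdot\nabla\varphi_b$$
are within $N^{-1/4}$ of their $m$-averages. Then $P(\Omega_0)\to1$.

For $|z|\le2\ell$, these empirical averages differ at $x$ and $x'$ by $O(\ell N^{-1/2})$. If also $x$ or $x'$ lies in $\Omega_0$, Taylor's formula gives
$$Y(x')=Y(x)+z+O(N^{-1/5})=y+O(N^{-1/5}). \tag{6.5}$$
Under $Q$, the variables $y$ and $z$ are tight, and the empirical averages at $x$ fluctuate by order $N^{-1/2}$. Thus $Q(|z|\le\ell,\ x'\in\Omega_0)\to1$.

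For fixed $z$ with $|z|\le2\ell$, multiply the one-particle densities at $t=z/\sqrt N$. The image of $P$ under $x\mapsto x'$ has $P$-density
$$\exp\big(z\cdot Y(x')-\tfrac12|z|^2+o(1)\big)$$
uniformly on $\Omega_0$. Let $M'$ be the law of $x'$ under the restriction of $Q$ to $\{|z|\le2\ell\}$. Change variables from $y$ to $z$ and use (6.5). Writing $\mathfrak g(\cdot)$ for the Lebesgue density of $\mathfrak g$, we obtain, uniformly on $\Omega_0$,
$$\frac{dM'}{dP}=(1+o(1))\,\mathfrak g(Y)\int_{|z|\le2\ell}e^{z\cdot Y-|z|^2/2}dz=(1+o(1))\,\kappa(Y). \tag{6.6}$$

*Step 4: comparison with $M_N$.* By (6.3), (6.5) and (6.6), any events $E_N$ satisfy
$$\limsup M'(E_N)\le t\limsup P(E_N)+C/\log t\qquad(t>1).$$
With (5.11), this gives $\varepsilon_1>0$, independent of $n$ and the $\varphi_a$, such that
$$\limsup P(E_N)\le\varepsilon_1\quad\Longrightarrow\quad\limsup(M_N+M')(E_N)<\varepsilon. \tag{6.7}$$

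Let $\Omega=\Omega_0\cap\{|r|\le\varepsilon\}$. Take a product $\chi$ of smooth cutoffs, supported in $\Omega$ and equal to 1 where all the defining bounds hold with half their thresholds. The cutoffs for $Y$ and for the empirical averages have gradients $O(1/\ell)$ and $O(N^{-1/4})$. So (6.4) gives
$$\limsup\Big(P(\chi\ne1)+\int|\nabla\chi|^2dP\Big)\le C\eta^2/\varepsilon^2.$$

Choose $\eta$ so small that (6.7) applies to $\{\chi\ne1\}$ and (6.1) applies to $\chi$. For large $N$, both $M_N$ and $M'$ then give $\Omega$ mass in $[1-2\varepsilon,1]$. By (6.4) and (6.6), $dM'/dM_N$ equals a constant times $e^{r+o(1)}$ on $\Omega$. Therefore
$$\frac{dM'}{dM_N}=1+O(\varepsilon)\quad\text{on }\Omega. \tag{6.8}$$

Put $f=\chi g_N$ and $\tilde f(x,y)=\zeta(z)f(x')$. Here $\zeta$ is a cutoff equal to 1 for $|z|\le\ell$ and 0 for $|z|\ge2\ell$, with gradient $O(1/\ell)$. By (6.8),
$$\big|\operatorname{Ent}_Q(\tilde f^2)-\operatorname{Ent}_{M_N}(f^2)\big|\le\omega(\varepsilon)+o(1). \tag{6.9}$$

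*Step 5: gradients.* Let $\xi=\nabla f(x')$ and $\mathbf v_a=N^{-1/2}(v_a(x_i))_{i\le N}$. For $|z|\le2\ell$,
$$\partial_{y_a}[f(x')]=\mathbf v_a\cdot\xi,\qquad\nabla_x[f(x')]=\xi-\sum_a(\mathbf v_a\cdot\xi)\nabla Y_a(x)+O(\ell N^{-1/2})|\xi|.$$
If $\nabla Y_a\cdot\nabla Y_b=\gamma_a\delta_{ab}$ and $\mathbf v_a=\nabla Y_a/\gamma_a$, Pythagoras' theorem gives
$$\Big|\xi-\sum_a(\mathbf v_a\cdot\xi)\nabla Y_a\Big|^2+\sum_a\gamma_a(\mathbf v_a\cdot\xi)^2=|\xi|^2.$$
The quantities $\nabla Y_a\cdot\nabla Y_b$ and $|\mathbf v_a-\nabla Y_a/\gamma_a|^2$ are empirical averages controlled on $\Omega_0$. So for $x'\in\Omega_0$, the two hypotheses hold up to arbitrarily small errors, provided the $\varphi_a$ are close enough to the $e_a$ and $N$ is large. The left side is then at most $(1+\varepsilon)|\xi|^2$.

Derivatives of $\zeta$ contribute $o(1)$. Using (6.8), we conclude that
$$\int\big(|\nabla_x\tilde f|^2+\nabla_y\tilde f\cdot\Gamma\nabla_y\tilde f\big)dQ\le\int|\nabla f|^2dM_N+\omega(\varepsilon)+o(1). \tag{6.10}$$

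*Step 6: the general case.* Subadditivity of entropy gives
$$\operatorname{Ent}_Q(\tilde f^2)\le\int\operatorname{Ent}_P(\tilde f^2)\,d\mathfrak g+\int\operatorname{Ent}_{\mathfrak g}(\tilde f^2)\,dP. \tag{6.11}$$
By the Gaussian log-Sobolev inequality and (6.2), the second term is at most $\frac4{\lambda_\infty}\int\nabla_y\tilde f\cdot\Gamma\nabla_y\tilde f\,dQ$. By Lemma 9(1) and tensorisation, the first is at most $\frac4{\hat\lambda}\int|\nabla_x\tilde f|^2dQ$.

Now (6.1), (6.9) and (6.10) give $\lim\delta_N(g_N)\ge-\omega(\varepsilon)$. Let $\varepsilon\to0$.

*Step 7: the symmetric case.* It suffices to show that the first term in (6.11) can be made at most $\omega(\varepsilon)+o(1)$.

Since $g_N$ is bounded in $H^1(P)$, it lies within $CE^{-1/2}$ in $L^2(P)$ of its projection onto the eigenvalues at most $E$ of $-\sum_iL_i$. By symmetry, this projection is a combination of the functions
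$$N^{-j/2}\sum_{i_1,\dots,i_j\text{ distinct}}e_{a_1}(x_{i_1})\cdots e_{a_j}(x_{i_j}),\qquad a_1\le\dots\le a_j,\quad\gamma_{a_1}+\dots+\gamma_{a_j}\le E.$$
There are finitely many of these, independently of $N$. They are orthogonal, and their norms converge to positive limits. Along a subsequence, the coefficients of the projection therefore converge.

Each of these functions differs from a fixed polynomial in the variables $Y_a^0=N^{-1/2}\sum_ie_a(x_i)$ by a term tending to zero in $P$-probability. This is classical [DM]. It follows by induction on $j$, multiplying by $Y_a^0$ and applying the law of large numbers to the terms with a repeated index.

Take $E$ large and truncate the resulting polynomial. We obtain an integer $n_0$ and a uniformly continuous function $\Psi$, with $|\Psi|\le\sup_N\|g_N\|_\infty$, such that
$$\limsup P\big(|g_N-\Psi(Y_1^0,\dots,Y_{n_0}^0)|>\varepsilon\big)\le\varepsilon_1/2.$$
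These choices do not depend on $n$ or the $\varphi_a$, so we may take $n\ge n_0$. Since $\|Y_a-Y_a^0\|_{L^2(P)}=\|\varphi_a-e_a\|_{L^2(m)}$, we may also arrange
$$\limsup P(|g_N-\Psi(Y)|>2\varepsilon)\le\varepsilon_1.$$

By (6.5) and (6.7), $Q(|\tilde f-\Psi(y)|>3\varepsilon)\le2\varepsilon+o(1)$. Thus the bounded function $\tilde f$ is close in $L^1(Q)$ to a function of $y$ alone. Uniform continuity of $t\log t$ gives $\int\operatorname{Ent}_P(\tilde f^2)\,d\mathfrak g\le\omega(\varepsilon)+o(1)$. ∎

## 7. Removing the defect

The usual tightening argument loses in the constant. We use instead a truncation argument in the spirit of the Brezis–Lieb lemma.

*Proof of Theorem 1.* Fix $0<\lambda'<\lambda<\lambda_*$. Integrals and norms in this section refer to $M_N$, and $\mathcal E(g)=4\int|\nabla g|^2$. Proposition 10 says that admissible functions satisfy
$$\lambda\operatorname{Ent}(g^2)\le\mathcal E(g)+C\|g\|_2^2. \tag{7.1}$$

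Suppose that, along a sequence $N\to\infty$, there are nonconstant admissible $g_N\ge0$ with
$$\|g_N\|_2=1,\qquad\mathcal E(g_N)\le\lambda'\operatorname{Ent}(g_N^2). \tag{7.2}$$
By (7.1), $\mathcal E(g_N)$ is bounded. Write $g_N=1+\sigma_Nf_N$, where $\sigma_N>0$ and $\|f_N\|_2^2+\mathcal E(f_N)=1$. The $\sigma_N$ are bounded.

By (7.1), $\int f_N^2\log^+f_N^2$ is bounded, so the $f_N^2$ are uniformly integrable. Pass to a subsequence along which $\sigma_N$ converges and the law of $|f_N|$ converges to a law $\pi$. Then $\int s^2\log^+s\,\pi(ds)<\infty$.

Let $A>1$ not be an atom of $\pi$. Dropping the index $N$, put
$$b=\max(-A,\min(f,A)),\qquad t=(|f|-A)_+.$$
Both functions are admissible, and $\mathcal E(f)=\mathcal E(b)+\mathcal E(t)$.

The function $J(u)=(1+u)^2\log(1+u)^2-(1+u)^2+1$ satisfies $0\le J(u)\le u^2(\log^+u^2+C)$. Hence
$$\operatorname{Ent}(g^2)=\int J(\sigma f)\le\int J(\sigma b)+\sigma^2\int_{|f|>A}f^2(\log f^2+C).$$
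Let $a=\|1+\sigma b\|_2^2$. Then $|\sqrt a-1|\le\sigma\|t\|_2$, so
$$\int J(\sigma b)=\operatorname{Ent}((1+\sigma b)^2)+a\log a-a+1\le\operatorname{Ent}((1+\sigma b)^2)+C\sigma^2\|t\|_2^2.$$
Since $\|t\|_2\le1$, (7.1) gives $\lambda\int t^2\log t^2\le\mathcal E(t)+C\|t\|_2^2$. Combining these three estimates,
$$\sigma^{-2}\delta_N(g)\ge\sigma^{-2}\delta_N(1+\sigma b)-\lambda\int k_A(|f|), \tag{7.3}$$
where, with $C$ independent of $A$,
$$k_A(s)=\mathbf 1_{s>A}\big(s^2\log s^2-(s-A)^2\log(s-A)^2+Cs^2\big).$$

We have $0\le k_A(s)\le C_As^2$. By uniform integrability, $\int k_A(|f_N|)\to\int k_A\,d\pi$. Also $k_A(s)\le C\mathbf 1_{s>A}s^2(1+\log s)$, so $\int k_A\,d\pi\to0$ as $A\to\infty$.

The first term on the right of (7.3) has nonnegative lower limit. If $\lim\sigma_N>0$, this is Proposition 13. If $\sigma_N\to0$, use the expansion
$$s^{-2}\delta_N(1+sb)=\mathcal E(b)-2\lambda\operatorname{Var}(b)+O_A(s).$$
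It shows that $\sigma_N^{-2}\delta_N(1+\sigma_Nb)=s^{-2}\delta_N(1+sb)+O_A(s+\sigma_N)$. Apply Proposition 13 for fixed small $s$, and then let $s\to0$.

Thus $\liminf\sigma_N^{-2}\delta_N(g_N)\ge0$. But (7.2) gives $\delta_N(g_N)\le-(\lambda-\lambda')\operatorname{Ent}(g_N^2)$. So $\sigma_N^{-2}\operatorname{Ent}(g_N^2)\to0$, and then $\mathcal E(f_N)\to0$ by (7.2). The Hellinger bound $\|g_N-1\|_2^2\le\operatorname{Ent}(g_N^2)$ gives $\|f_N\|_2\to0$. This contradicts the normalisation of $f_N$.

Hence $\liminf\lambda_N\ge\hat\lambda$ and $\liminf\lambda_N^{\rm sym}\ge\lambda_\infty$. With (4.1), Theorem 1 follows. ∎

*Proof of Theorem 2.* Section 3 shows that (b), (c) and (d) are equivalent. Each $\lambda_N$ is positive, so Theorem 1 shows that (a) and (c) are equivalent. ∎

## 8. The counterexample and propagation of chaos

*Proof of Proposition 3.* Let $m$ be the uniform law, and put $z=\bar\rho(e^{ix})$. Then $\hat F=\bar H+|z|^2/2$. Since $-u_{\bar\rho}''=u_{\bar\rho}$, (2.2) gives $\hat D\ge\bar I+2|z|^2$.

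Weissler's inequality [We] states that, for $g\ge0$ with Fourier coefficients $\hat g_j$,
$$\operatorname{Ent}_m(g^2)\le2\sum_j|j|\,|\hat g_j|^2.$$
It gives $2H(\cdot|m)\le I(\cdot|m)$, so $\hat\lambda\ge2$. Applying Lemma 9(1) to $(1+t\cos x)m$ with $t\to0$ gives $\hat\lambda\le2$. Thus $\lambda_N\to2$.

Now take a single law $\rho=g^2m$ with $g\ge0$, and put $T=\sum_{|j|\ge2}j^2|\hat g_j|^2$. Weissler's inequality gives
$$D(\rho)-2(F(\rho)-F_*)\ge2T+|z|^2. \tag{8.1}$$
Write $g=a+b\cos(x-x_0)+r$, where $b=2|\hat g_1|$ and $\|r\|_2^2\le T/4$. Since $g\ge0$, we have $b\le2a$, and so $1=\|g\|_2^2\le3a^2+T/4$. Integrating $g^2\cos(x-x_0)$ gives $ab\le|z|+C\sqrt T$.

If $T\le1$, then $a\ge1/2$, so $b^2\le C(T+|z|^2)$. If $T>1$, the same bound follows from $b^2\le2$. Hence
$$F(\rho)-F_*\le\tfrac12I(\rho|m)+\tfrac12|z|^2\le C(T+|z|^2).$$
With (8.1), this gives $\lambda_\infty>2$. ∎

*Proof of Corollary 4.* By (5.2), $H(\rho_0^{\otimes N}|M_N)\le CN$. Theorem 2 then gives $H(\nu_t|M_N)\le CNe^{-ct}$.

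By the Otto–Villani theorem [BGL], the inequality $\lambda H\le I$ implies $\mathcal W_2^2\le4H/\lambda$. Apply this to $M_N$ and to $P$, and use $H(M_N|P)\le C$. The triangle inequality gives the first claim.

For the second claim we use the interpolation argument of [DGPS]. Couple (1.1) synchronously with independent McKean–Vlasov processes $\bar X^i$. The Hessian of $U_N$ is bounded below uniformly in $N$, and independence gives
$$\sum_i\mathbb E|\nabla_iU_N(\bar X_t)-\nabla u_{\rho_t}(\bar X^i_t)|^2\le C\rho_t\langle x\rangle^q.$$
By Gronwall's lemma, $\mathcal W_2^2(\nu_t,\rho_t^{\otimes N})\le Ce^{Ct}$. Letting $N\to\infty$ in the first claim now gives $\mathcal W_2^2(\rho_t,m)\le Ce^{-ct}$. Consequently
$$N^{-1}\mathcal W_2^2(\nu_t,\rho_t^{\otimes N})\le C\min\big(e^{Ct}N^{-1},\ e^{-ct}+N^{-1}\big)\le CN^{-\vartheta}.\qquad∎$$
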